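\documentclass{article}
\usepackage[british]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem{question}{Question}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}
\title{Measure-preserving actions of random quotients of hyperbolic groups at densities above $1/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
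\maketitle

\begin{abstract}
Gromov conjectured that random groups do not act smoothly on compact manifolds. We prove a measure-preserving form of this conjecture in the density model. Let $\Gamma$ be a random quotient of a non-elementary hyperbolic group at density $d>1/4$ and length $l$. With probability tending to $1$, if a finite index subgroup of $\Gamma$ acts by $C^1$ diffeomorphisms on a closed connected manifold of dimension at most $e^{cl}$ and preserves a probability measure, then the action has finite image. Every linear representation of such a subgroup of degree at most $e^{cl}$, over any field, also has finite image. There is no bound on the index in either statement. The main tool is a cocycle superrigidity theorem, for which the density $1/4$ is sharp.
\end{abstract}

\section{Introduction}

Property (T) is the basic rigidity property of random groups. For quotients of free groups it was established at densities above $1/3$ by \.Zuk \cite{Zuk} (see also \cite{KK}). Ashcroft \cite{Ash} extended this to quotients of any non-elementary hyperbolic group. For free groups the threshold is now known to be $1/4$, by work of Ashcroft \cite{Ash14} and Oppenheim \cite{Opp}. Gromov conjectured a nonlinear form of rigidity: in a suitable model, a random group should not act smoothly on compact manifolds. Fisher \cite[Conjecture 4.22 and the discussion after it]{Fisher} proposed the density model in the Property (T) range as such a model.

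\begin{question*}[Gromov--Fisher]
At densities where a random group has Property (T), does every smooth action of it on a compact manifold have finite image?
\end{question*}

We answer this affirmatively for measure-preserving actions, in dimensions up to an exponential function of the relator length.

Let $G$ be a non-elementary hyperbolic group with finite symmetric generating set $S$ and growth rate $\hh$. Torsion is allowed. A \emph{random quotient at density $d\in(0,1)$ and length $l$} is a group $\Gamma=G/\langle\langle\mathcal R_l\rangle\rangle$, where $\mathcal R_l$ is a uniformly random subset of size $\lfloor e^{\hh ld}\rfloor$ of a set $\mathcal A_l$. We allow two choices of $\mathcal A_l$.
\begin{itemize}
\item In the \emph{annulus model} of \cite{Ash}, $\mathcal A_l=\{g\in G: l-\omega(l)\le |g|\le l\}$. Here $\omega$ may be any function that eventually exceeds a constant $\omega_0=\omega_0(G,S)$.
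\item In the \emph{classical model}, $G$ is free, $S$ consists of a basis and its inverses, and $\mathcal A_l$ is the set of cyclically reduced words of length $l$.
\end{itemize}

\begin{theoremalph}\label{A}
Let $\Gamma$ be a random quotient of $G$ at density $d>1/4$. With probability tending to $1$ as $l\to\infty$, the following hold for every finite index subgroup $\Lambda\le\Gamma$ and every closed connected smooth manifold $M$ of dimension at most $\exp\{\hh l(d-1/4)/8\}$.
\begin{enumerate}[label=$\roman*)$]
\item Every action of $\Lambda$ on $M$ by $C^1$ diffeomorphisms that preserves a Borel probability measure has finite image.
\item For every volume-preserving action of $\Lambda$ on $M$ by bi-Lipschitz homeomorphisms, almost every orbit is finite.
\end{enumerate}
\end{theoremalph}

If $G$ is torsion-free, $d<1/2$ and $\omega(l)=o(l)$, then $\Gamma$ is infinite and hyperbolic with high probability \cite{Oll}.

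The closest earlier result is due to Fisher and Silberman \cite{FS}, who exclude volume-preserving actions for infinitely presented groups in Gromov's graph model. Their argument uses the fact that those groups have no finite quotients. The main difficulty in the density model is that this information is unavailable. Hyperbolic groups need not be residually finite \cite{OAI}, but to our knowledge it remains open whether random groups above density $1/4$ are. We therefore have to control all finite index subgroups at once, without knowing what they are. For linear actions we obtain the following.

\begin{theoremalph}\label{B}
Let $\Gamma$ be a random quotient of $G$ at density $d>1/4$. With probability tending to $1$, every homomorphism $\Lambda\to\GL_n(F)$ has finite image, for every finite index subgroup $\Lambda\le\Gamma$, every field $F$, and every $n\le\exp\{\hh l(d-1/4)/4\}$.
\end{theoremalph}

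In the classical model, Kozma and Lubotzky \cite{KL} rule out representations of $\Gamma$ itself in any fixed degree, at every positive density. Their result does not pass to subgroups of unbounded index. Indeed, for $d<1/6$ some finite index subgroup maps onto $\mathbb Z$ \cite{OW,Agol}, so the conclusions of Theorems \ref{A} and \ref{B} fail there.

Both theorems rest on a fixed point theorem. For a local field $\KK$, let $Y_n(\KK)$ be the symmetric space or extended Bruhat--Tits building of $\GL_n(\KK)$.

\begin{theoremalph}\label{C}
Let $\Gamma$ be a random quotient of $G$ at density $d>1/4$. With probability tending to $1$, every isometric action of $\Gamma$ on $L^2(\Omega;Y_n(\KK))$ has a fixed point, for every standard probability space $\Omega$, every local field $\KK$, and every $n\le\exp\{\hh l(d-1/4)/4\}$. In particular, every square-integrable $\GL_n(\KK)$-valued cocycle over a probability-preserving action of $\Gamma$ preserves a measurable field of norms.
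\end{theoremalph}

Since $Y_1(\RR)=\RR$, the case $n=1$, $\KK=\RR$ is Property (T). In the classical model this case is Oppenheim's theorem, and by \cite{Ash14} the density $1/4$ in Theorem \ref{C} cannot be lowered. In that model our estimates also give a spectral gap that does not shrink with $l$.

\begin{theoremalph}\label{D}
In the classical model, let $q=|S|-1$, $1/4<d<1/2$ and $\eta>0$. With probability tending to $1$, for every unitary representation $\pi$ of $\Gamma$ without non-zero invariant vectors,
$$\frac1{|S|}\sum_{s\in S}\pi(s)\ \le\ \frac{q^{5/4-d}+q^{d-1/4}}{q+1}+\eta .$$
\end{theoremalph}

Theorem \ref{A} does not settle the Gromov--Fisher question in full, since it needs an invariant measure and a bound on the dimension. Removing the bound would in particular exclude infinite unitary representations of every finite degree. We leave the following open.

\begin{question}
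Is a random group at density $1/4<d<1/2$ non-linear? In a fixed dimension, must each of its smooth actions on a closed manifold preserve a probability measure?
\end{question}

\subsection{The structure of the paper}
Section \ref{sec:norms} describes the spaces $Y_n(\KK)$. Section \ref{sec:criterion} gives a fixed point criterion: it suffices that appending one generator to a long random word does not noticeably increase its mean squared displacement.

To verify the criterion we cut each relator into four blocks, as Oppenheim does in \cite{Opp}. The blocks are chosen in Section \ref{sec:counting}. Pairs of adjacent blocks form a random graph, whose average degree is exponentially large when $d>1/4$. In Section \ref{sec:graphs} we show that this graph samples squared distances correctly for \emph{every} configuration of points in $Y_n(\KK)$. As this is a pointwise inequality, it can be integrated over any $\Omega$, which is why the index plays no role.

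Section \ref{sec:smooth} contains no probability. It shows that a differentiable action of a Kazhdan group with an invariant measurable metric has finite orbits, or else yields an infinite linear representation of small degree. Section \ref{sec:proofs} proves the four theorems.

\subsection{Some notation}
We write $S_j(G)$ and $B_j(G)$ for spheres and balls in $G$, and $\avg$ for a uniform average over a finite set. An event holds \emph{a.a.s.} if its probability tends to $1$ as $l\to\infty$. The letters $c,C$ denote positive constants depending only on $G$, $S$ and $d$, which may change from line to line. We fix $d>1/4$, take $l$ large, and put
$$U=B_{\lfloor l/4\rfloor+1}(G),\quad W=|U|,\quad N=\lfloor e^{\hh ld}\rfloor,\quad n_l=\lfloor e^{\hh l(d-1/4)/4}\rfloor,\quad \varepsilon=l\sqrt{W/N}.$$
By submultiplicativity and Coornaert's theorem \cite{Coo},
\begin{equation}\label{eq:growth}
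e^{\hh j}\le |S_j(G)|\le|B_j(G)|\le Ce^{\hh j}.
\end{equation}
Thus $N/W$ is comparable to $e^{\hh l(d-1/4)}$, and $\varepsilon$ is exponentially small.

\section{Spaces of norms}\label{sec:norms}

Let $\KK$ be a local field. If $\KK$ is $\RR$ or $\mathbb C$, then $Y_n(\KK)$ is the set of norms on $\KK^n$ that come from inner products. Otherwise it is the set of ultrametric norms, and a basis $(e_i)$ is \emph{orthogonal} for a norm $y$ if $y(\sum a_ie_i)=\max|a_i|\,y(e_i)$.

In both cases any two norms $y,z$ have a common orthogonal basis. Let $\lambda_1\ge\dots\ge\lambda_n$ be the numbers $\log(y(e_i)/z(e_i))$ for such a basis. Then
$$\dist(y,z)=(\lambda_1^2+\dots+\lambda_n^2)^{1/2}$$
is a proper, $\GL_n(\KK)$-invariant CAT(0) metric \cite{GI,Par,BH}. For $n'\le n$, the space $Y_{n'}(\KK)$ embeds isometrically in $Y_n(\KK)$.

If $\KK$ is archimedean, put $\LL=\KK$. Otherwise let $\LL$ be a valued extension of $\KK$ whose absolute value takes every positive value.

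\begin{lemma}\label{lem:coords}
There are matrices $g_y\in\GL_n(\LL)$, for $y\in Y_n(\KK)$, with the following property for all $y,z$. If $\KK$ is archimedean, the singular values of $g_y^{-1}g_z$ are the numbers $e^{\lambda_j}$. Otherwise, the largest absolute value of a $j\times j$ minor of $g_y^{-1}g_z$ is $e^{\lambda_1+\dots+\lambda_j}$.
\end{lemma}
\begin{proof}
Choose an orthogonal basis $(e_i)$ for $y$, and $a_i\in\LL$ with $|a_i|\,y(e_i)=1$. Let $g_y$ have columns $a_ie_i$. Another choice multiplies $g_y$ on the right by a unitary matrix in the archimedean case, and by an element of $\GL_n$ of the valuation ring otherwise. This does not change the quantities in the statement. We may therefore use a common orthogonal basis, for which $g_y^{-1}g_z$ is diagonal with entries of absolute value $e^{\lambda_j}$.
\end{proof}

For a probability space $\Omega$, the space $L^2(\Omega;Y)$ consists of the measurable maps $\Omega\to Y$ at square-integrable distance from a constant, with the $L^2$ metric. It is a complete CAT(0) space when $Y$ is \cite{Sturm}.

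A cocycle $\alpha:\Gamma\times\Omega\to\GL_n(\KK)$ over a probability-preserving action is \emph{square-integrable} if $x\mapsto\dist(y,\alpha(g,x)y)$ lies in $L^2$ for all $g\in\Gamma$ and $y\in Y_n(\KK)$. In that case $(g\sigma)(gx)=\alpha(g,x)\sigma(x)$ defines an isometric action on $L^2(\Omega;Y_n(\KK))$. Its fixed points are invariant fields of norms.

We use two standard facts about complete CAT(0) spaces \cite{Sturm}. If $m$ is the midpoint of $x$ and $y$, then for all $z$,
\begin{equation}\label{eq:cat}
\dist(z,m)^2\le\tfrac12\dist(z,x)^2+\tfrac12\dist(z,y)^2-\tfrac14\dist(x,y)^2.
\end{equation}
Every finite family $(m_s)$ has a barycentre $b$, and for all $z$,
\begin{equation}\label{eq:var}
\avg_s\dist(z,m_s)^2\ge\dist(z,b)^2+\avg_s\dist(b,m_s)^2.
\end{equation}

\section{A criterion for fixed points}\label{sec:criterion}

Let $G$ act isometrically on a complete CAT(0) space $\mathcal Y$. For $\sigma\in\mathcal Y$ and $a\in G$, put
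$$\Phi_\sigma(a)=\dist(\sigma,a\sigma)^2,\qquad \En(\sigma)=\avg_{s\in S}\Phi_\sigma(s),\qquad L_\sigma(a)=\avg_{s\in S}\Phi_\sigma(as)-\Phi_\sigma(a).$$
The triangle inequality gives
\begin{equation}\label{eq:triv}
\Phi_\sigma(a)\le|a|^2\,|S|\,\En(\sigma).
\end{equation}
The next result is an energy decrease argument of the kind used in \cite{Gro,IN}.

\begin{theorem}\label{thm:criterion}
Suppose there is a probability measure $\gamma$ on $B_l(G)$ such that $\sum_a\gamma(a)L_\sigma(a)\le\En(\sigma)/4$ for all $\sigma\in\mathcal Y$. Then $G$ fixes a point of $\mathcal Y$.
\end{theorem}
\begin{proof}
Fix $\sigma$ with $\En=\En(\sigma)>0$. Let $m_s$ be the midpoint of $\sigma$ and $s\sigma$, and let $\sigma'$ be the barycentre of $(m_s)_{s\in S}$. Put $\delta=\dist(\sigma,\sigma')$ and $V=\avg_s\dist(\sigma',m_s)^2$.

By \eqref{eq:var} with $z=\sigma$, we have $\delta^2+V\le\En/4$. Since $s^{-1}m_s=m_{s^{-1}}$, we have $\dist(\sigma',s\sigma')\le\dist(\sigma',m_s)+\dist(\sigma',m_{s^{-1}})$. Hence
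\begin{equation}\label{eq:drop}
\En(\sigma')\le4V\le\En-4\delta^2.
\end{equation}
Let $a\in B_l(G)$ and $z=a^{-1}\sigma$. By \eqref{eq:cat}, \eqref{eq:var} and \eqref{eq:triv},
\begin{align*}
L_\sigma(a)&=\avg_s\dist(z,s\sigma)^2-\dist(z,\sigma)^2\\
&\ge\En/2+2\dist(z,\sigma')^2-2\dist(z,\sigma)^2\ \ge\ \En/2-4\delta l\sqrt{|S|\En}.
\end{align*}
Averaging against $\gamma$ gives $\delta^2\ge\En/(256|S|l^2)$. Together with \eqref{eq:drop}, this yields
$$\En(\sigma')\le\Big(1-\frac1{64|S|l^2}\Big)\En(\sigma),\qquad\dist(\sigma,\sigma')\le\sqrt{\En(\sigma)}.$$
Iterating $\sigma\mapsto\sigma'$ produces a Cauchy sequence whose limit has energy zero.
\end{proof}

\section{Counting factorisations in hyperbolic groups}\label{sec:counting}

\begin{definition}
A \emph{splitting} is a set $\mathcal Q\subseteq U^4$ with $|\mathcal Q|\ge ce^{\hh l}$, such that $(u_1,u_2,u_3,u_4)\mapsto u_1u_2u_3u_4$ maps $\mathcal Q$ injectively into $\mathcal A_l$.
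\end{definition}

In the annulus model we need splittings that differ only by a generator inserted in the middle.

\begin{lemma}\label{lem:split}
In the annulus model, with $\omega_0$ large enough, there is a set $\mathcal P\subseteq U^4$ such that for each $s\in S\cup\{1\}$ the set
$$\mathcal Q_s=\{(u_1,u_2s,u_3,u_4):(u_1,u_2,u_3,u_4)\in\mathcal P\}$$
is a splitting.
\end{lemma}
\begin{proof}
Let $k=\lfloor(l-1)/4\rfloor$. For each element of $S_{4k}(G)$, choose one factorisation into four elements of length $k$. Let $\mathcal P_0$ be the resulting set of quadruples, so $|\mathcal P_0|\ge e^{4\hh k}$. Put $p_s(u)=u_1u_2su_3u_4$.

Fix $s$, and an element $x$ of length $j\le4k+1$. A quadruple $u\in\mathcal P_0$ with $p_s(u)=x$ is determined by $a=u_1u_2$. The element $a$ lies within $2k+1$ of both $1$ and $x$. By hyperbolicity, it lies within $2k-j/2+C$ of the midpoint of a fixed geodesic from $1$ to $x$. So by \eqref{eq:growth},
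\begin{equation}\label{eq:fibre}
|p_s^{-1}(x)|\le Ce^{\hh(4k-j)/2}.
\end{equation}
Summing over $x$, at most $Ce^{4\hh k}e^{-\hh w/2}$ quadruples have $|p_s(u)|<4k-w$. Fix a constant $w$ so large that at least half of $\mathcal P_0$ has $|p_s(u)|\ge4k-w$ for every $s$.

On this half, every $p_s$ has bounded fibres by \eqref{eq:fibre}. A greedy choice then gives a subset $\mathcal P$ of size at least $ce^{\hh l}$ on which every $p_s$ is injective. The values of $p_s$ on $\mathcal P$ have length between $l-w-4$ and $l$, so we may take $\omega_0=w+4$.
\end{proof}

\section{Sampling distances along random graphs}\label{sec:graphs}

\subsection{Counting configurations}
We first show that, up to scale and a small error, few distance matrices come from points of $Y_n(\KK)$. Over $\RR$ we use Warren's bound \cite{War} (see \cite{Alon}): $m$ real polynomials of degree at most $D$ in $k$ variables have at most $(8eDm)^k$ sign patterns in $\{-,0,+\}^m$.

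For other fields we adapt the zero pattern argument of R\'onyai, Babai and Ganapathy \cite{RBG} to valuations. Working over $\mathbb Z$ in order to treat all fields at once follows Nelson \cite{Nel}.

\begin{lemma}\label{lem:patterns}
Let $P_1,\dots,P_m\in\mathbb Z[z_1,\dots,z_k]$ have degree at most $D$. Suppose the absolute values of the coefficients of each sum to at most $H\ge1$. As $\LL$ ranges over all non-archimedean valued fields and $z$ over $\LL^k$, the number of sets $\{i:|P_i(z)|>1\}$ is at most $m(mD+1)^k\log_2(6H)$.
\end{lemma}
\begin{proof}
List the sets as $I_1,\dots,I_t$ in order of non-decreasing size. Let $z^{(j)}$ be a point giving $I_j$, and put $Q_j=\prod_{i\in I_j}P_i$. If $i<j$, then $I_i$ does not contain $I_j$, and so $|Q_i(z^{(j)})|<|Q_j(z^{(j)})|$. By the ultrametric inequality, $Q_j$ is not an integer combination of $Q_1,\dots,Q_{j-1}$.

The $2^t$ subset sums of the $Q_j$ are therefore distinct. They involve at most $(mD+1)^k$ monomials, with coefficients bounded by $tH^m\le(2H)^m$. Hence $2^t\le(6H)^{m(mD+1)^k}$.
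\end{proof}

\begin{lemma}\label{lem:net}
Let $n=n_l$ and $\eta=l^{-9}$. There is a set $\mathcal F$ of functions $U\times U\to[0,1]$, with $\log|\mathcal F|\le ClWn^3$, that has the following property. Let $\KK$ be a local field, let $T>0$, and let $y_u,z_v\in Y_n(\KK)$ satisfy $\dist(y_u,z_v)\le T$ for all $u,v\in U$. Then some $F\in\mathcal F$ satisfies $|F(u,v)-\dist(y_u,z_v)/T|\le\eta$ for all $u,v$.
\end{lemma}
\begin{proof}
Let $\tau_1,\dots,\tau_J$ be a grid of spacing $\eta/(2\sqrt n)$ covering $[-\sqrt n,\sqrt n]$, with $J\le10n/\eta$. Take $n\times n$ matrices of variables $X_u,Z_v$ and scalar variables $t_1,\dots,t_J$. A configuration determines a point with $X_u=g_{y_u}^{-1}$, $Z_v=g_{z_v}$ and $|t_i|=e^{-\tau_iT}$.

Suppose $\KK$ is non-archimedean. Consider the products of a variable $t_i$ with a minor of some $X_uZ_v$. There are at most $4^nW^2J$ of them, in $2Wn^2+J$ variables, and we may take $D=2n+1$ and $H=n^{2n}$. By Lemma \ref{lem:patterns}, the logarithm of the number of patterns is at most $ClWn^3$. By Lemma \ref{lem:coords}, the pattern determines each $(\lambda_1+\dots+\lambda_j)/T$ to within $\eta/(2\sqrt n)$, for every pair $(y_u,z_v)$. It therefore determines each $\lambda_j/T$ to within $\eta/\sqrt n$, and $\dist(y_u,z_v)/T$ to within $\eta$.

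Suppose $\KK$ is archimedean, and take $t_i>0$. Consider the coefficients of the characteristic polynomials of the Hermitian matrices $t_i^2(X_uZ_v)^*(X_uZ_v)-I$. These are $nW^2J$ polynomials of degree at most $6n$ in at most $4Wn^2+J$ real variables. By Descartes' rule, which is exact for real-rooted polynomials, their signs determine how many of the $\lambda_j/T$ exceed each $\tau_i$. So the signs determine $\dist(y_u,z_v)/T$ to within $\eta$. Warren's bound gives the same estimate for the number of patterns.

For each pattern that occurs, choose one configuration with that pattern and put its function $\dist(y_u,z_v)/T$ in $\mathcal F$.
\end{proof}

\subsection{The sampling inequality}
Let $X_1,\dots,X_N$ be independent, identically distributed random $U\times U$ matrices. Suppose that each is either zero or has a single non-zero entry, equal to $1$. Put
$$A=\mathbb E X_1,\qquad \widehat A=\frac1N\sum_iX_i,$$
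and assume that the entries of $A$ are at most $C/W^2$. Thus $N\widehat A$ is the adjacency matrix of a random bipartite multigraph. We write $\langle A,F\rangle=\sum_{u,v}A(u,v)F(u,v)$.

\begin{theorem*}[Matrix Bernstein inequality, {\cite[Theorem 1.6]{Tropp}}]
Let $Z_i$ be independent real $k\times k$ random matrices with mean zero and $\|Z_i\|\le R$. Suppose that $\|\sum\mathbb EZ_iZ_i^T\|$ and $\|\sum\mathbb EZ_i^TZ_i\|$ are at most $V$. Then for $t>0$,
$$\mathbb P\Big(\Big\|\sum Z_i\Big\|\ge t\Big)\le2k\exp\Big\{\frac{-t^2/2}{V+Rt/3}\Big\}.$$
\end{theorem*}

\begin{lemma}\label{lem:sampling}
The following holds a.a.s. Let $\mathcal Y=L^2(\Omega;Y_n(\KK))$, where $n\le n_l$ and $\Omega$, $\KK$ are arbitrary. For points $o,y_u,z_v\in\mathcal Y$, put
$$D(u,v)=\dist(y_u,z_v)^2,\qquad\rho^2=\avg_u\dist(o,y_u)^2+\avg_v\dist(o,z_v)^2.$$
Then $|\langle\widehat A-A,D\rangle|\le Cl^{-3}\rho^2$. For points in a Hilbert space, $|\langle\widehat A-A,D\rangle|\le2\varepsilon\rho^2$.
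\end{lemma}
\begin{proof}
We first check that three events hold a.a.s.
\begin{enumerate}[label=$\arabic*)$]
\item $\|\widehat A-A\|\le\varepsilon/W$.
\item Every row and column sum of $\widehat A-A$ has absolute value at most $\varepsilon/W$.
\item $|\langle\widehat A-A,F^2\rangle|\le l^{-9}$ for all $F\in\mathcal F$, where $F^2$ is the entrywise square.
\end{enumerate}
For $1)$, apply Bernstein's inequality to $Z_i=X_i-A$. The matrices $\mathbb EX_iX_i^T$ and $\mathbb EX_i^TX_i$ are diagonal with entries at most $C/W$, so we may take $R=2$ and $V=CN/W$. With $t=l\sqrt{N/W}$, the failure probability is at most $2We^{-cl^2}$. The scalar case and a union bound give $2)$.

By Hoeffding's inequality, $3)$ fails with probability at most $2|\mathcal F|\exp\{-2l^{-18}N\}$. This tends to $0$, since $Wn_l^3/N$ is exponentially small.

Assume $1)$--$3)$. Put $f(u)=\dist(o,y_u)$ and $g(v)=\dist(o,z_v)$, and write
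$$D(u,v)=f(u)^2+g(v)^2+B(u,v).$$
By $2)$, the first two terms contribute at most $\varepsilon\rho^2$ to $|\langle\widehat A-A,D\rangle|$. In a real Hilbert space $B(u,v)=-2\langle y_u-o,z_v-o\rangle$, which contributes at most $\varepsilon\rho^2$ by $1)$. This proves the second claim.

Both $D$ and $\rho^2$ are integrals over $\Omega$, so it suffices to prove the first claim for points of $Y_{n_l}(\KK)$. We may assume $\rho>0$. Put $T=l^3\rho$. Move to $o$ every point $y_u$ or $z_v$ at distance more than $T$ from $o$, and define $D',B'$ from the new configuration. All its distances are at most $2T$. So Lemma \ref{lem:net} and $3)$ give
$$|\langle\widehat A-A,D'\rangle|\le5l^{-9}(2T)^2=20l^{-3}\rho^2.$$
By $2)$, it follows that $|\langle\widehat A-A,B'\rangle|\le(20l^{-3}+\varepsilon)\rho^2$.

We have $B'(u,v)=B(u,v)$ if neither point was moved, and $B'(u,v)=0$ otherwise. The triangle inequality gives $|B(u,v)|\le2f(u)g(v)$. Hence, with $f_1=f\mathbf 1_{f>T}$ and $g_1=g\mathbf 1_{g>T}$,
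$$|B-B'|\le2f_1\otimes g+2f\otimes g_1.$$
Since $\avg f_1\le\rho^2/T$ and $\avg g\le\rho$, we have $\langle A,f_1\otimes g\rangle\le Cl^{-3}\rho^2$. By $1)$, the quantity $\langle\widehat A,f_1\otimes g\rangle$ exceeds this by at most $\varepsilon\rho^2$. The term $f\otimes g_1$ is symmetric. As $A$ and $\widehat A$ have non-negative entries, $|\langle\widehat A-A,B-B'\rangle|\le Cl^{-3}\rho^2$, and the claim follows.
\end{proof}

\section{Differentiable actions of Kazhdan groups}\label{sec:smooth}

Let $\Lambda$ be a finitely generated group with Property (T). We use (T) in the following form \cite{BHV}. In any orthogonal representation, the distance from a vector to the subspace of invariant vectors is at most a constant times its largest displacement by a generator.

\begin{theorem}\label{thm:smooth}
Let $\Lambda$ act by homeomorphisms on a closed smooth $n$-manifold $M$, $n\ge1$, preserving an ergodic probability measure $\nu$. Suppose that every element is differentiable $\nu$-almost everywhere, and that the derivatives preserve a measurable Riemannian metric $|\cdot|_x$ defined $\nu$-almost everywhere. Then either $\nu$ is supported on a finite orbit, or some finite index subgroup of $\Lambda$ has a homomorphism to $\GL_{n^2}(\mathbb C)$ with infinite image.
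\end{theorem}

Embed $M$ in some $\RR^p$, and let $\pi_x$ be the orthogonal projection to $T_xM$. Extend $|\cdot|_x$ to $\RR^p$ by taking the orthogonal sum with the standard norm on the normal space. For almost every $x$ and every $g\in\Lambda$, as $y\to x$ in $M$,
\begin{equation}\label{eq:diff}
\begin{split}
y-x&=\pi_x(y-x)+o(|y-x|),\\
gy-gx&=D_xg\,\pi_x(y-x)+o(|y-x|).
\end{split}
\end{equation}
In particular,
\begin{equation}\label{eq:ratio}
|gy-gx|_{gx}\,/\,|y-x|_x\to1.
\end{equation}

The first step is due to Zimmer \cite{Zim} for smooth volume-preserving actions. We give a proof that covers our hypotheses.

\begin{lemma}\label{lem:discrete}
The space $L^2(M,\nu)$ is the closed span of its finite-dimensional $\Lambda$-invariant subspaces.
\end{lemma}
\begin{proof}
For $r>0$, put
$$F_r(x,y)=(1+|y-x|_x/r)^{-n},\qquad\xi_r(x,y)=F_r(x,y)/\|F_r(x,\cdot)\|_{L^2(\nu)}.$$
By the Besicovitch differentiation theorem, $\liminf_{r\to0}\nu(B(x,r))/r^n>0$ for almost every $x$. For such $x$ and small $r$, the quantity $\|F_r(x,\cdot)\|^2$ is at least a positive multiple of $r^n$. Outside any fixed neighbourhood of $x$ we have $F_r(x,\cdot)^2=O(r^{2n})$. So the probability measures $\xi_r(x,\cdot)^2\nu$ converge to the point mass at $x$ as $r\to0$.

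Fix $g\in\Lambda$ and a typical $x$. By \eqref{eq:ratio}, on a small enough neighbourhood $O$ of $x$ the ratio $F_r(gx,gy)/F_r(x,y)$ is as close to $1$ as we like, uniformly in $r$. As $r\to0$, the proportion of the $L^2$ mass of either function of $y$ that lies in $O$ tends to $1$. Hence $\|\xi_r(gx,g\,\cdot)-\xi_r(x,\cdot)\|\to0$. By dominated convergence, the unit vectors $\xi_r\in L^2(\nu\times\nu)$ are almost invariant. By (T), there are invariant vectors $\zeta_r$ with $\|\zeta_r-\xi_r\|_2\to0$.

The closed span in the statement equals $L^2(\mathcal K)$, where $\mathcal K$ is the Kronecker $\sigma$-algebra. Each $\zeta_r$ is the kernel of a compact operator commuting with $\Lambda$, so it is $\mathcal K\otimes\mathcal K$-measurable. Let $f$ be bounded with $\mathbb E(f\mid\mathcal K)=0$, and let $\phi$ be continuous. Then
$$\int f\phi\,d\nu=\lim_{r\to0}\iint f(x)\phi(y)\,\xi_r^2\,d\nu\,d\nu=\lim_{r\to0}\iint f(x)\phi(y)\,\zeta_r^2\,d\nu\,d\nu=0.$$
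Thus $f=0$, and $L^2(\mathcal K)=L^2(\nu)$.
\end{proof}

Discrete spectrum still allows profinite actions, which is where \cite{FS} uses the absence of finite quotients. We exclude them by a doubling argument, modelled on the classical proof that Lie groups have no small subgroups.

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
By Lemma \ref{lem:discrete} and Mackey's theorem \cite{Mac}, the action on $(M,\nu)$ is measurably isomorphic to a translation action on a space $K/H$. Here $K$ is a compact metrisable group, $H$ is a closed subgroup, and $\Lambda\to K$ has dense image. If $H$ is open, then $\nu$ is supported on a finite orbit. Assume that it is not.

Let $\theta:K\to M$ be the resulting equivariant map, and write $|\cdot|_k$ and $\pi_k$ for $|\cdot|_{\theta(k)}$ and $\pi_{\theta(k)}$. For $t\in K$, put
$$v_t(k)=\theta(kt)-\theta(k)\in\RR^p.$$
This function vanishes if $t\in H$, and is almost everywhere non-zero if $t\notin H$. In the latter case put $e_t(k)=v_t(k)/|v_t(k)|_k$.

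Below, $o(1)$ denotes a function on $K$ that tends to $0$ in Haar measure as $t\to1$ in $K\setminus H$. It makes no difference whether its size is measured by $|\cdot|_k$ or by the standard norm. Translation is continuous for convergence in measure, so $v_t=o(1)$.

\emph{Step 1: the form of $v_t$.}
Through its derivatives, $\Lambda$ acts orthogonally on the space of $L^2$ sections $k\mapsto w(k)\in T_{\theta(k)}M$. Let $\mathcal V$ be the subspace of invariant sections. Since $\Lambda$ is ergodic on $K$, the pointwise inner product of two invariant sections is constant. Hence $\dim\mathcal V\le n$.

By \eqref{eq:diff} and \eqref{eq:ratio}, the bounded sections $\pi_ke_t(k)$ differ from $e_t$ by $o(1)$, and they are almost invariant as $t\to1$. Let $w_t$ be the orthogonal projection of this section to $\mathcal V$. By (T), $e_t=w_t+o(1)$ and $\|w_t\|\to1$. The map $t\mapsto w_t$ is continuous on $K\setminus H$, because $t\mapsto e_t$ is continuous in measure there.

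Let $\psi(a)=a/(1+a)$, and define $r(t)>0$ by
$$\int_K\psi\big(|v_t(k)|_k/r(t)\big)\,dk=1/2.$$
Since $|\psi(a)-\psi(b)|\le|\log(a/b)|$, equation \eqref{eq:ratio} shows that the integrand is almost invariant as $t\to1$. By (T) and ergodicity it tends to $1/2$ in $L^2$. So $|v_t(k)|_k/r(t)=1+o(1)$. We conclude that $r(t)\to0$ and
\begin{equation}\label{eq:form}
v_t=r(t)\,(w_t+o(1)).
\end{equation}

The sections $w_t$ form a bounded subset of a finite-dimensional space, so $w_t(kt^{\pm1})=w_t(k)+o(1)$. We also have $v_{t^2}(k)=v_t(k)+v_t(kt)$ and $v_{t^{-1}}(k)=-v_t(kt^{-1})$. Since Haar measure is right invariant, \eqref{eq:form} gives
\begin{equation}\label{eq:double}
v_{t^2}=r(t)\,(2w_t+o(1)),\qquad v_{t^{-1}}=r(t)\,(-w_t+o(1)).
\end{equation}

\emph{Step 2: $K$ may be taken to be a Lie group.}
By \eqref{eq:form} and \eqref{eq:double}, there is a neighbourhood $O$ of $1$ such that every $t\in O\setminus H$ satisfies
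$$r(t)\le1,\qquad t^2\notin H,\qquad r(t^2)\ge\tfrac32r(t).$$
Repeated squaring shows that every subgroup contained in $O$ lies in $H$. By the Peter--Weyl theorem, $O$ contains a closed normal subgroup whose quotient is a Lie group. This subgroup acts trivially on $K/H$. We replace $K$ by the quotient, to which Step 1 still applies.

\emph{Step 3: $\dim K/H\le n$.}
Let $\mathfrak m$ be a complement to the Lie algebra of $H$ in that of $K$. For $X$ on a small sphere about $0$ in $\mathfrak m$, we have $\exp X\notin H$. On this sphere the map
$$X\longmapsto w_{\exp X}-w_{\exp(-X)}\in\mathcal V$$
is continuous and odd. By \eqref{eq:double}, $w_{t^{-1}}+w_t\to0$, so the map has no zero if the sphere is small enough. The Borsuk--Ulam theorem gives $\dim\mathfrak m\le\dim\mathcal V\le n$.

\emph{Step 4: the representation.}
The identity component $K^0$ acts transitively on a component of $K/H$, preserving a Riemannian metric. This component has dimension between $1$ and $n$. So the image $\overline K$ of $K^0$ in its isometry group is a compact connected Lie group of dimension between $1$ and $n(n+1)/2$.

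The preimage $\Lambda_0$ of $K^0$ has finite index in $\Lambda$ and dense image in $\overline K$. If $\overline K$ is a torus, take a non-trivial character of it. Otherwise take its adjoint representation. In either case we obtain a representation of $\Lambda_0$ of degree at most $n^2$ with infinite image.
\end{proof}

\section{Rigidity in random quotients of hyperbolic groups}\label{sec:proofs}

Let $r_1,\dots,r_N$ be independent uniform elements of $\mathcal A_l$. Enlarging $\{r_1,\dots,r_N\}$ at random to a set of size $N$ gives a uniformly random such set. We may therefore assume that every $r_i$ lies in $\mathcal R_l$. We regard actions of $\Gamma$ as actions of $G$.

\begin{lemma}\label{lem:halves}
Let $\mathcal Q$ be a splitting. A.a.s., for every isometric action of $\Gamma$ on a space as in Theorem \ref{C} and every point $\sigma$,
$$\Big|\avg_{\mathcal Q}\Phi_\sigma(u_1u_2)-\avg_{\mathcal Q}\Phi_\sigma(u_3u_4)\Big|\le Cl^{-1}\En(\sigma).$$
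For actions on Hilbert spaces, the right hand side may be replaced by $C\varepsilon l^2\En(\sigma)$.
\end{lemma}
\begin{proof}
If $r_i$ is the product of $(u_1,u_2,u_3,u_4)\in\mathcal Q$, let $X_i$ and $X_i'$ have their single entry at $(u_1,u_2)$ and $(u_3,u_4)$ respectively. Otherwise let both be zero. The entries of $A=\mathbb EX_1$ and $A'=\mathbb EX'_1$ are at most $W^2/|\mathcal A_l|\le C/W^2$. So Lemma \ref{lem:sampling} applies to both sequences.

Take $o=\sigma$, $y_u=u^{-1}\sigma$ and $z_v=v\sigma$. Then $D(u,v)=\Phi_\sigma(uv)$, and $\rho^2\le Cl^2\En(\sigma)$ by \eqref{eq:triv}. If $u_1u_2u_3u_4$ is trivial in $\Gamma$, then $\Phi_\sigma(u_1u_2)=\Phi_\sigma(u_3u_4)$. Hence $\langle\widehat A,D\rangle=\langle\widehat A',D\rangle$, and so
$$|\langle A,D\rangle-\langle A',D\rangle|\le Cl^{-1}\En(\sigma).$$
In the Hilbert case the bound is $C\varepsilon l^2\En(\sigma)$. The left hand side is $|\mathcal Q|/|\mathcal A_l|\ge c$ times the quantity in the statement.
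\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We verify the hypothesis of Theorem \ref{thm:criterion}.

In the annulus model, apply Lemma \ref{lem:halves} to the splittings $\mathcal Q_s$ of Lemma \ref{lem:split}. For every $s\in S\cup\{1\}$, the average of $\Phi_\sigma(u_1u_2s)$ over $\mathcal P$ is within $Cl^{-1}\En(\sigma)$ of the same number, namely $\avg_{\mathcal P}\Phi_\sigma(u_3u_4)$. Therefore
$$\avg_{\mathcal P}L_\sigma(u_1u_2)\le Cl^{-1}\En(\sigma)\le\En(\sigma)/4,$$
and we take $\gamma$ to be the distribution of $u_1u_2$.

In the classical model, let $q=|S|-1$ and $k=\lfloor l/2\rfloor+1$. Cut each word of $\mathcal A_l$ into pieces of lengths $k$ and $l-k$, and halve each piece as evenly as possible. This gives a splitting.

The number of reduced words of length $j$ with given first and last letters is $q^{j-1}/(q+1)+O(1)$. Indeed, the transition matrix on letters is symmetric, with eigenvalues $q$ (simple) and $\pm1$. So each of the two pieces is uniformly distributed on its sphere, up to a factor $1+O(q^{-l/2})$.

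Let $f_j$ and $L_j$ be the averages of $\Phi_\sigma$ and $L_\sigma$ over $S_j(G)$. Since $q^{-l/2}\le\varepsilon$, Lemma \ref{lem:halves} and \eqref{eq:triv} give
\begin{equation}\label{eq:classical}
f_k-f_{l-k}\le Cl^{-1}\En(\sigma),\qquad\text{and}\quad f_k-f_{l-k}\le C\varepsilon l^2\En(\sigma)\ \text{ in a Hilbert space.}
\end{equation}
Now $f_1-f_0=L_0$, and for $j\ge1$,
$$f_{j+1}-f_j=(1+1/q)L_j+(f_j-f_{j-1})/q.$$
Hence
\begin{equation}\label{eq:comb}
f_k-f_{l-k}=\sum_{j<k}b_jL_j,
\end{equation}
where the coefficients $b_j\ge0$ depend only on $q$ and $l$, and $b_{k-1}\ge1$. Take $\gamma$ to be the mixture of the uniform measures on the spheres $S_j(G)$, with weights proportional to $b_j$.
\end{proof}

From now on, assume that $\Gamma$ satisfies the conclusion of Theorem \ref{C}. Every isometric action of $\Gamma$ on a separable Hilbert space then has a fixed point. So $\Gamma$ and its finite index subgroups have Property (T) \cite{BHV}.

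\begin{proof}[Proof of Theorem \ref{B}]
Let $\Lambda\le\Gamma$ have finite index, and let $n\le n_l$. A homomorphism $\Lambda\to\GL_n(\KK)$, with $\KK$ local, induces a cocycle over the finite set $\Gamma/\Lambda$. By Theorem \ref{C}, $\Lambda$ preserves a norm on $\KK^n$. So every eigenvalue in $\KK$ of an element of $\Lambda$ has absolute value $1$.

Now consider a homomorphism $\Lambda\to\GL_n(F)$. We may assume that $F$ is finitely generated. Suppose some element has an eigenvalue $\mu$ that is not a root of unity. By \cite[Lemma 4.1]{Tits}, $F(\mu)$ embeds in a local field in which $|\mu|\ne1$, a contradiction.

So all eigenvalues are roots of unity of degree at most $n$ over $F$, and there are only finitely many of these. Each composition factor over $\overline F$ thus has finitely many traces, and has finite image by Burnside's theorem. The image of $\Lambda$ is therefore virtually unipotent. It is amenable and has Property (T), so it is finite.
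\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $n=\dim M\ge1$, so that $n^2\le n_l$. In both cases $\Gamma$ acts on $\Gamma\times_\Lambda M$, a finite union of copies of $M$, and preserves the induced probability measure. Derivatives exist almost everywhere; in case $ii)$ this is Rademacher's theorem. In a measurable orthonormal frame for a smooth metric, they form a $\GL_n(\RR)$-valued cocycle that is bounded for each group element. By Theorem \ref{C}, $\Lambda$ preserves a measurable Riemannian metric on $M$.

Theorem \ref{thm:smooth} now applies to almost every ergodic component of the invariant measure. Theorem \ref{B} excludes its second alternative, so almost every orbit is finite. This proves $ii)$.

In case $i)$, it follows that a finite index subgroup of $\Lambda$ fixes a point $x$. Its action on $T_xM$ has finite image by Theorem \ref{B}. So some finite index subgroup $\Lambda_1$ fixes $x$ with trivial derivative. Let $Z$ be the closed, non-empty set of points that $\Lambda_1$ fixes with trivial derivative.

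Thurston's stability theorem \cite{Thu} states that a non-trivial finitely generated group of germs of $C^1$ diffeomorphisms, fixing a point with trivial derivative, has a non-trivial homomorphism to $\RR$. The group $\Lambda_1$ has Property (T), so it has no such homomorphism. It therefore acts trivially near each point of $Z$. Thus $Z$ is open, so $Z=M$ and $\Lambda_1$ acts trivially.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Let $\lambda$ be the top of the spectrum of $P=\avg_s\pi(s)$. By Property (T), $\lambda<1$. The bound in the theorem exceeds $2\sqrt q/(q+1)$, so we may assume that $\lambda$ does too. Write
$$\lambda=\frac{qx+x^{-1}}{q+1},\qquad x=q^{-\vartheta},\qquad0<\vartheta<1/2.$$
The average of $\pi$ over $S_j(G)$ is a polynomial in $P$. Its value $\phi_j$ at $\lambda$ satisfies $\phi_0=1$, $\phi_1=\lambda$ and
$$q(\phi_{j+1}-x\phi_j)=x^{-1}(\phi_j-x\phi_{j-1}).$$
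Since $\lambda\ge x$, induction gives $\phi_j\ge x^j$.

Let $\sigma$ run through unit vectors with $\|P\sigma-\lambda\sigma\|\to0$. Then $\En(\sigma)\to2(1-\lambda)$ and $L_j\to2(1-\lambda)\phi_j$. By \eqref{eq:classical} and \eqref{eq:comb},
$$q^{-\vartheta l/2}\le\phi_{k-1}\le C\varepsilon l^2\le Cl^3q^{-(d-1/4)l/2}.$$
So $\vartheta\ge d-1/4-C(\log l)/l$. As $\lambda$ is a continuous decreasing function of $\vartheta\in(0,1/2)$, the theorem follows.
\end{proof}

\begin{thebibliography}{BdlHV08}

\bibitem[Ago13]{Agol} I. Agol. The virtual Haken conjecture. \emph{Doc. Math.}, 18:1045--1087, 2013.

\bibitem[Alo95]{Alon} N. Alon. Tools from higher algebra. In \emph{Handbook of Combinatorics}. Elsevier, 1995.

\bibitem[Ash22a]{Ash} C. J. Ashcroft. Property (T) in random quotients of hyperbolic groups at densities above $1/3$. arXiv:2202.12318, 2022.

\bibitem[Ash22b]{Ash14} C. J. Ashcroft. Random groups do not have Property (T) at densities below $1/4$. arXiv:2206.14616, 2022.

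\bibitem[BdlHV08]{BHV} B. Bekka, P. de la Harpe, and A. Valette. \emph{Kazhdan's Property (T)}. Cambridge University Press, 2008.

\bibitem[BH99]{BH} M. Bridson and A. Haefliger. \emph{Metric Spaces of Non-Positive Curvature}. Springer, 1999.

\bibitem[Coo93]{Coo} M. Coornaert. Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov. \emph{Pacific J. Math.}, 159:241--270, 1993.

\bibitem[Fis08]{Fisher} D. Fisher. Groups acting on manifolds: around the Zimmer program. arXiv:0809.4849, 2008.

\bibitem[FS08]{FS} D. Fisher and L. Silberman. Groups not acting on manifolds. arXiv:0801.0875, 2008.

\bibitem[GI63]{GI} O. Goldman and N. Iwahori. The space of $p$-adic norms. \emph{Acta Math.}, 109:137--177, 1963.

\bibitem[Gro03]{Gro} M. Gromov. Random walk in random groups. \emph{Geom. Funct. Anal.}, 13:73--146, 2003.

\bibitem[IN05]{IN} H. Izeki and S. Nayatani. Combinatorial harmonic maps and discrete-group actions on Hadamard spaces. \emph{Geom. Dedicata}, 114:147--188, 2005.

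\bibitem[KK13]{KK} M. Kotowski and M. Kotowski. Random groups and Property (T): \.Zuk's theorem revisited. \emph{J. Lond. Math. Soc.}, 88:396--416, 2013.

\bibitem[KL18]{KL} G. Kozma and A. Lubotzky. Linear representations of random groups. arXiv:1810.01529, 2018.

\bibitem[Mac64]{Mac} G. W. Mackey. Ergodic transformation groups with a pure point spectrum. \emph{Illinois J. Math.}, 8:593--600, 1964.

\bibitem[Nel18]{Nel} P. Nelson. Almost all matroids are nonrepresentable. \emph{Bull. Lond. Math. Soc.}, 50:245--248, 2018.

\bibitem[Oll04]{Oll} Y. Ollivier. Sharp phase transition theorems for hyperbolicity of random groups. \emph{Geom. Funct. Anal.}, 14:595--679, 2004.

\bibitem[Ope26]{OAI} OpenAI. A torsion-free hyperbolic group that is not residually finite. Preprint, github.com/openai/math, 2026.

\bibitem[Opp26]{Opp} I. Oppenheim. The property (T) threshold for random groups and Banach fixed point properties. arXiv:2609.21255, 2026.

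\bibitem[OW11]{OW} Y. Ollivier and D. T. Wise. Cubulating random groups at density less than $1/6$. \emph{Trans. Amer. Math. Soc.}, 363:4701--4733, 2011.

\bibitem[Par00]{Par} A. Parreau. Immeubles affines: construction par les normes et \'etude des isom\'etries. \emph{Contemp. Math.}, 262:263--302, 2000.

\bibitem[RBG01]{RBG} L. R\'onyai, L. Babai, and M. K. Ganapathy. On the number of zero-patterns of a sequence of polynomials. \emph{J. Amer. Math. Soc.}, 14:717--735, 2001.

\bibitem[Stu03]{Sturm} K.-T. Sturm. Probability measures on metric spaces of nonpositive curvature. \emph{Contemp. Math.}, 338:357--390, 2003.

\bibitem[Thu74]{Thu} W. P. Thurston. A generalization of the Reeb stability theorem. \emph{Topology}, 13:347--352, 1974.

\bibitem[Tit72]{Tits} J. Tits. Free subgroups in linear groups. \emph{J. Algebra}, 20:250--270, 1972.

\bibitem[Tro12]{Tropp} J. A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 12:389--434, 2012.

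\bibitem[War68]{War} H. E. Warren. Lower bounds for approximation by nonlinear manifolds. \emph{Trans. Amer. Math. Soc.}, 133:167--178, 1968.

\bibitem[Zim91]{Zim} R. J. Zimmer. Spectrum, entropy, and geometric data for smooth actions of Kazhdan groups. \emph{Israel J. Math.}, 75:65--80, 1991.

\bibitem[\.Zuk03]{Zuk} A. \.Zuk. Property (T) and Kazhdan constants for discrete groups. \emph{Geom. Funct. Anal.}, 13:643--670, 2003.

\end{thebibliography}
\end{document}
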